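# Purely absolutely continuous spectrum for the Anderson model on hyperbolic square lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at weak bounded disorder the entire spectrum of the Anderson model on the hyperbolic lattice $\{4,q\}$, $q\ge5$, is purely absolutely continuous, for every single-site density. For $\{4,5\}$, Becker and Oltman had obtained this on an unspecified set of positive measure. The proof rests on a criterion valid on every Cayley graph: there is no singular spectrum where $H-E$ is bounded below on $\ell^1$. We also obtain intervals of purely absolutely continuous spectrum on $\mathbb Z^d\,\square\,\{4,5\}$ for every $d$.

## 1. Introduction

Let $H=A+V$ act on $\ell^2(X)$, where $A$ is the adjacency operator of a graph $X$. Throughout, the $V_x$ are i.i.d. with a density $\rho$ supported in $[-\lambda,\lambda]$. Let $\mu_x$ be the spectral measure of $\delta_x$. We say that $H$ is *purely a.c.* on $I$ if almost surely $\mu_x^{\rm sing}(I)=0$ for all $x$. It has *positive densities* on $I$ if almost surely $d\mu_x^{\rm ac}/dE>0$ a.e. on $I$ for all $x$. We sometimes assume:

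**(P)** $\rho$ is bounded, and is bounded below by a positive constant on $[-b,b]$, where $0<b\le\lambda$.

Let $\mathcal G_{4,q}$ be the tessellation graph with $q$ squares at each vertex, and let $\mathcal X_d=\mathbb Z^d\,\square\,\mathcal G_{4,5}$.

### Previous results

Becker and Oltman [BO, Theorem 1.1] proved the following under (P). If $\lambda\le10^{-4}$ (for $d=0$) or $\lambda\le1/5$ (for $d\ge1$), then $H$ on $\mathcal X_d$ is purely a.c. with positive densities on some deterministic subset of $\sigma(A)$ of positive measure. When $b=\lambda\le2$, they find such a subset of $\sigma(A)+[-\lambda,\lambda]$. These sets are not shown to contain an interval. Their interval results require laws close to a Cauchy law, possibly convolved with bounded noise. I know of no stronger result for these graphs.

On regular trees, Klein [Kl] treated the interior of the free spectrum. Aizenman and Warzel [AW1, AW2] treated the spectral edges and conjectured that the whole spectrum is purely a.c. at weak bounded disorder. Drogin and Smart [DS] proved this for regular densities, using the tree recursion. On $\mathbb Z^d$, $d\ge3$, the preprint [O] obtains an interval of purely a.c. spectrum; there the spectral edges are localized.

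### New results

**Theorem 1.** For every $q\ge5$ there is $\lambda_q>0$ such that, for $\lambda\le\lambda_q$ and every density $\rho$, the operator $H$ on $\mathcal G_{4,q}$ is purely a.c. on all of $\mathbb R$. If $q=5$ and (P) holds, it has positive densities on $\sigma(A)+(-b,b)$.

**Theorem 2.** On $\mathcal X_d$, the operator $H$ is purely a.c. on $I$ in each of the following cases.

* **(a)** $d=0$, $\lambda<3/5$, and $I=(-\frac35+\lambda,\frac35-\lambda)$.
* **(b)** $d\in\{1,2\}$, $I=[-E_*,E_*]$ with $0<E_*<5-2d$, and $\lambda\le\lambda_0(E_*)$, a positive threshold.
* **(c)** $d\ge3$, $\lambda<1/5$, (P) holds with $b=\lambda$, and $I=[E_+-\varepsilon,E_+]$, where $E_+=\|A\|+\lambda$ and $\varepsilon=\varepsilon(d,\rho)>0$.

In (a) and (b), the set $I\cap\sigma(A)$ contains an interval, and under (P) the densities are positive on this set. In (c) they are positive on $I$.

Part (a) contains the case $d=0$ of [BO, Theorem 1.1], with an interval and with $3/5$ in place of $10^{-4}$. For $d\ge1$, Theorem 2 supplies intervals, for example for the uniform law, but it does not contain their theorem or cover the whole spectrum. The thresholds $\lambda_q$ and $\lambda_0$ are not computed.

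Everything except 2(c) rests on the following criterion. Let $n(E)$ be the density of the measure $\mathbb E\mu_x$.

**Theorem 3.** Let $X$ be a Cayley graph of an infinite finitely generated group, and let $I$ be a Borel set. Suppose that for each $E\in I$ there is $c>0$ such that, almost surely,
$$\|(H-E)f\|_1\ge c\|f\|_1\qquad\text{for all }f\in\ell^1(X).\tag{1}$$
Then $H$ is purely a.c. on $I$, with positive densities on $I\cap\{n>0\}$.

Condition (1) is stable under small bounded potentials. Theorem 1 therefore reduces to a deterministic estimate.

**Proposition 4.** Let $q\ge5$ and $E\in(-q,q)$. There is $c>0$ such that $\|(A-E)f\|_1\ge c\|f\|_1$ for all $f\in\ell^1(\mathcal G_{4,q})$.

**Sources of the ideas.** Playing resonances against tightness of a normalized Green function is due to [AW1], and is also the strategy of [BO]. Lemma 5 is a variant of the zero–one argument of Jakšić and Last [JL]. Lemma 6 was suggested by Frączyk's theorem that sparse factors of i.i.d. are approximately hyperfinite [Fr] (see also [CHV]); we prove it using Föllmer's drift [Fö]. Lemma 7 uses the standard Markov completion of a covariance along a tree.

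## 2. Proof of Theorem 3

Let $\Gamma$ be the group, $o$ its identity, $S$ the symmetric generating set, and $\Delta=|S|$. For $z=E+i\eta$ with $\eta>0$, put
$$\psi_x=(H-z)^{-1}\delta_x,\qquad G_{yx}=\psi_x(y),\qquad w_x=\|\psi_x\|_2 .$$
Then $\|H-z\|^{-1}\le w_x\le\eta^{-1}$ and $\eta w_x^2=\operatorname{Im}G_{xx}$. We use three standard facts [AW3].

* **(F1)** Neither $\Sigma(z):=V_o-1/G_{oo}$ nor $\psi_o/G_{oo}$ depends on $V_o$.
* **(F2)** The measure $\mu_o^{\rm sing}$ is carried by the energies where $|G_{oo}(E+i\eta)|\to\infty$. The measure $\mu_o^{\rm ac}$ has density $\pi^{-1}\operatorname{Im}G_{oo}(E+i0)$.
* **(F3)** With the other potentials fixed, $\int_{\mathbb R}\mu_o(B)\,dV_o=|B|$ for Borel sets $B$.

Each $G_{xy}$ is the Cauchy transform of a finite measure. It is not identically zero, since its leading coefficient at infinity counts shortest paths from $x$ to $y$. So its boundary values are finite and nonzero a.e. By Fubini, almost every $E$ is *regular*: almost surely, all $G_{xy}(E+i0)$ exist and are finite and nonzero.

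**Lemma 5.** Let $E$ be regular, and let $\eta_j\downarrow0$ and $a_j>0$ be deterministic. The event $Z_x=\{a_jw_x(E+i\eta_j)\to0\}$ has probability $0$ or $1$.

*Proof.* Fix $x$. By Fubini and non-atomicity, for almost every $V\in Z_o$ there is $V'\in Z_o$ that differs from $V$ exactly at $x$ and has $G'_{xo}(E+i0)\ne0$. The resolvent identity
$$\psi_o-\psi_o'=(V_x'-V_x)\,G'_{xo}\,\psi_x$$
then gives $V\in Z_x$. Thus $Z_o$ agrees almost surely with the invariant event $\bigcap_xZ_x$, and ergodicity applies. ∎

Realize $V_y$ as a fixed function of $B^y_1$, where $(B^y)_{y\in\Gamma}$ are independent Brownian motions on $[0,1]$. The group permutes these motions, and *covariant* refers to this action.

**Lemma 6.** Let $(F_x)$ be covariant random variables, bounded above and below by positive constants. Suppose that $\mathbb EF_o=1$ and $F_o\le KF_s$ for $s\in S$. For every $\tau>0$ there are covariant random functions $\pi_x:\Gamma\to[0,1]$ with $\|\pi_x\|_1\le1$ such that, for $s\in S$ and $t>0$,
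$$\mathbb E\big[F_o\|\pi_o-\pi_s\|_1\big]\le\sqrt{8\log K/\tau},\qquad 
\mathbb E\big[F_o;\ F_o>t,\ \|\pi_o\|_1<1\big]\le e^\tau/t .$$

*Proof.* Apply martingale representation and Itô's formula to the positive martingale with terminal value $F_x$. This gives
$$\log F_x=\sum_y\int_0^1b_x(y,r)\,dB^y_r-\tfrac12\|b_x\|^2,$$
where $b_x$ is predictable, the norm is that of $L^2(\Gamma\times[0,1])$, and $\mathbb E\|b_x\|^2<\infty$. By uniqueness of the representation, $b$ is covariant.

Under $\mathbb Q=F_o\mathbb P$, Girsanov's theorem makes $\tilde B^y=B^y-\int b_o(y,r)\,dr$ independent Brownian motions, and
$$\log(F_o/F_s)=\sum_y\int_0^1(b_o-b_s)(y,r)\,d\tilde B^y_r+\tfrac12\|b_o-b_s\|^2 .$$
Since $F_o$ is bounded, the stochastic integral is square integrable under $\mathbb Q$ and has mean zero. Hence
$$\mathbb E_{\mathbb Q}\|b_o-b_s\|^2\le2\log K .$$

Let $\beta_x$ be the nearest point to $b_x/\sqrt\tau$ in the unit ball, and put $\pi_x(y)=\int_0^1\beta_x(y,r)^2dr$. Then
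$$\|\pi_o-\pi_s\|_1\le2\|\beta_o-\beta_s\|\le2\|b_o-b_s\|/\sqrt\tau,$$
which gives the first bound.

The variable $F_o^2e^{-\|b_o\|^2}$ is the stochastic exponential of $2b_o$, so its mean is at most $1$. Since $\|\pi_o\|_1<1$ implies $\|b_o\|^2<\tau$, the second bound follows. ∎

### Step 1: the mean of $w_o$ is not carried by rare events

Let $E\in I$, $\eta\le c/2$ and $m=\mathbb Ew_o$. Put
$$F_x=\frac1{am}\sum_y(2\Delta)^{-\operatorname{dist}(x,y)}w_y,\qquad a=\sum_y(2\Delta)^{-\operatorname{dist}(o,y)}\le2 .$$
Lemma 6 applies with $K=2\Delta$, and $w_o\le2mF_o$.

By (1), $\|(H-z)f\|_1\ge\frac c2\|f\|_1$. This inequality also holds for functions with values in a Hilbert space. For finitely supported $f$, pair the values with a standard Gaussian vector in their span and average. The general case follows by continuity.

Apply it to $f(x)=\pi_x(o)\psi_x$. Since $\sum_s\psi_{xs}+(V_x-z)\psi_x=\delta_x$,
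$$((H-z)f)(x)=\pi_x(o)\delta_x+\sum_{s\in S}\big(\pi_{xs}(o)-\pi_x(o)\big)\psi_{xs}.$$
For covariant $\Psi\ge0$ we have $\mathbb E\sum_x\Psi(x,o)=\mathbb E\sum_y\Psi(o,y)$. This shows that $f$ is almost surely summable, and that
$$\frac c2\,\mathbb E\big[w_o\|\pi_o\|_1\big]\le1+\sum_s\mathbb E\big[w_o\|\pi_o-\pi_s\|_1\big]\le1+2m\Delta\sqrt{8\log K/\tau}.$$
Split $\mathbb Ew_o/m=1$ according to whether $F_o\le t$, or $\|\pi_o\|_1=1$, or neither. We get
$$1\le\mathbb E\min\Big(\frac{w_o}m,2t\Big)+\frac2{cm}+\frac{4\Delta}c\sqrt{\frac{8\log K}\tau}+\frac{2e^\tau}t .$$
Choose $\tau$ and then $t$, independently of $\eta$, so that the last two terms sum to at most $1/2$. We conclude:

> **(∗)** There is no sequence $\eta_j\downarrow0$ along which $m\to\infty$ and $w_o/m\to0$ almost surely.

### Step 2: resonances contradict (∗)

Take $\eta_j=1/j$ and define
$$J_j(E)=\int\frac{\rho(v)\,dv}{|v-\Sigma(E+i\eta_j)|},\qquad \mathcal N=\{E:J_j(E)\to\infty\}.$$
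The random set $\mathcal N$ does not depend on $V_o$. We claim that $\mathbb P(E\in\mathcal N)=0$ for every regular $E\in I$.

Suppose not. Then $m_j\ge\mathbb E|G_{oo}|=\mathbb EJ_j\to\infty$ by Fatou's lemma. By (F1), $w_o=|G_{oo}|Y_j$ with $Y_j$ independent of $V_o$, so
$$\mathbb E[J_jY_j/m_j]=1 .$$
Therefore $Y_j/m_j\to0$ in probability on the event $\{E\in\mathcal N\}$. Since $G_{oo}$ has a finite limit, $w_o/m_j\to0$ almost surely on this event, along a subsequence. By Lemma 5 the convergence then holds with probability one, contradicting (∗).

### Step 3: conclusion

By Fubini, $|\mathcal N\cap I|=0$ almost surely. Then (F3) gives $\mu_o(\mathcal N\cap I)=0$ almost surely.

Almost surely $V_o$ is a Lebesgue point of $\rho$ with $\rho(V_o)>0$, so $\int\rho(v)|v-V_o|^{-1}dv=\infty$. By (F2), $\mu_o^{\rm sing}$ is carried by the energies where $\Sigma(E+i\eta_j)\to V_o$. By Fatou's lemma these energies lie in $\mathcal N$. Hence $\mu_o^{\rm sing}(I)=0$ almost surely, and the same holds at every vertex.

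It follows that $n(E)=\pi^{-1}\mathbb E\operatorname{Im}G_{oo}(E+i0)$ a.e. on $I$. Lemma 5 with $a_j=\sqrt{\eta_j}$ now gives $\operatorname{Im}G_{oo}(E+i0)>0$ almost surely, for a.e. $E\in I$ with $n(E)>0$. Fubini and covariance finish the proof. ∎

## 3. Proof of Proposition 4

The graph $\mathcal G_{4,q}$ is the Cayley graph of
$$W=\langle s_1,\dots,s_q\mid s_i^2=1,\ s_is_{i+1}=s_{i+1}s_i\ (i\bmod q)\rangle .$$
We also write $s_i$ for the operator $f\mapsto f(\cdot\,s_i)$. Let $R=\langle s_1,s_2,s_3,s_4\rangle$, and let $D=\langle s_1,s_4\rangle$, an infinite dihedral group.

In §§3.1–3.3 we work on $R$ with the operator
$$T=s_1+s_2+s_3+s_4-e,\qquad e\in\mathbb R,\quad0<|e|<4 .$$
Constants may depend on $e$. In §3.4 we sum the resulting inequality over the cosets of $R$.

### 3.1 A tree of squares

We use the following names for left cosets in $R$:

* a *cell* is a coset of $\langle s_2,s_3\rangle$;
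* a *link* is a coset of $\langle s_1,s_2\rangle$ or $\langle s_3,s_4\rangle$;
* a *line* is a coset of $D$.

Cells and links are 4-cycles. Since
$$R=\langle s_1,s_2\rangle*_{\langle s_2\rangle}\langle s_2,s_3\rangle*_{\langle s_3\rangle}\langle s_3,s_4\rangle,$$
they are the vertices and edges of a 4-regular tree $\mathcal T$. Each link shares one side with each of the two cells it joins. In this section, distances are measured in $\mathcal T$, with an element of $R$ represented by its cell.

The *cross* $\hat Q$ of a cell $Q$ is the union of its four links. It consists of $Q$ and eight outer vertices, each with one neighbour in $Q$. Hence:

> **(O)** If $f$ is supported on a cell and $f(x)\ne0$, then $Tf\neq0$ at both outer neighbours of $x$.

A line $\gamma=\{x_n\}_{n\in\mathbb Z}$ runs along a geodesic $(Q_n)$ of $\mathcal T$, called its *path*, with $x_n\in Q_n$. Two consecutive links of the path meet only in a vertex of $\gamma$. So the paths of distinct lines share at most one link.

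Write $Q_n=(x_n,y_n^+,z_n,y_n^-)$ in cyclic order, with neighbours as follows.

| vertex | neighbours in $R$ |
|---|---|
| $x_n$ | $x_{n-1},\ x_{n+1},\ y_n^+,\ y_n^-$ |
| $y_n^\pm$ | $x_n,\ z_n,\ y_{n\pm1}^\mp,\ \bar y_n^\pm$ |
| $z_n$ | $y_n^+,\ y_n^-,\ \bar z_n^+,\ \bar z_n^-$ |

The *side links* of the path are $L_n^\pm=\{y_n^\pm,z_n,\bar z_n^\pm,\bar y_n^\pm\}$. Let $\gamma_n$ be the line through $z_n$. The stabilizer of $\gamma$ in $R$ acts transitively on $\gamma$.

### 3.2 A vector-valued solution of $Tu=0$

Given vectors $(u_x)_{x\in R}$ in a Hilbert space, write $Uh=\sum_xh(x)u_x$ for finitely supported $h$. For $F\subset R$, let $\mathcal H_F$ be the closed span of $\{u_x:x\in F\}$, and let $P_F$ be the projection onto it.

**Lemma 7.** There are unit vectors $u_x$, with Gram matrix invariant under left multiplication by $R$, having the following properties.

1. $UTf=0$ for finitely supported $f$. Conversely, if $h$ is supported on the crosses of a finite subtree and $Uh=0$, then $h=Tf$ with $f$ supported on the cells of that subtree.
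2. For any root of $\mathcal T$ there are orthogonal subspaces $\mathcal K_Q\subset\mathcal H_{\hat Q}$ such that the crosses of any subtree containing the root span the sum of its $\mathcal K_Q$. If $v,v'$ lie in the spans of the crosses on opposite sides of a link $L$, then $\langle v,v'\rangle=\langle v,P_Lv'\rangle$.
3. The four vectors on a link $L$ are linearly independent, and $\|P_Lu_y\|\le C\theta^{\operatorname{dist}(L,y)}$ for some fixed $\theta\in(0,1)$.

*Proof. One cross.* Identify a cross with the points $(\pm\frac12,\pm\frac12)$, $(\pm\frac32,\pm\frac12)$, $(\pm\frac12,\pm\frac32)$, making the $s_1$- and $s_3$-edges horizontal. The identification is unique up to coordinate reflections. Take $u_x=e^{ik\cdot x}$ in $L^2$ of normalized arclength on the curve
$$\{k\in[-\pi,\pi]^2:2\cos k_1+2\cos k_2=e\}.$$
The Gram matrix is invariant under translations and coordinate reflections. The four inner vertices give four independent relations $UT\delta_x=0$.

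There are no other relations. Indeed, split a relation into its four parity components under the reflections. Each component says that
$$\chi_1(k_1/2)\,\chi_2(k_2/2)\,(a_0+a_1\cos k_1+a_2\cos k_2)=0$$
on the curve, where $\chi_i\in\{\cos,\sin\}$. Since $(\cos k_1,\cos k_2)$ fills a nondegenerate segment, $(a_0,a_1,a_2)$ is proportional to $(-e,2,2)$.

*Gluing.* Start from the cross of the root, whose span is the first summand, and add cells one at a time. A new cross $\hat Q$ meets the earlier ones in exactly a link $L$, on which the two Gram matrices agree. Identify the two copies of $\mathcal H_L$, and adjoin $\mathcal K_Q=\mathcal H_{\hat Q}\ominus\mathcal H_L$ as a new orthogonal summand.

This gives property 2. That property determines the whole Gram matrix from those of the crosses. The Gram matrix is therefore independent of the root and $R$-invariant.

For the converse in property 1, write $h=h_1+h_2$, with $h_2$ on the last cross and $h_1$ on the earlier ones. Then $Uh_2=Uk$ for some $k$ supported on the attaching link. Apply the one-cross case to $h_2-k$ and induction to $h_1+k$.

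*Decay.* Independence on a link follows from (O). Let $L_1,\dots,L_4$ be consecutive links of a geodesic, and suppose $0\ne v\in\bigcap_i\mathcal H_{L_i}$. For $p\in L$, put $\nu(L,p)=\sum_{y\in L,\,y\sim p}u_y$. By property 1 and (O), the links $L_i$ and $L_{i+1}$ share a vertex $p_i$, and
$$v\in\operatorname{span}\{u_{p_i},\nu(L,p_i)\}\qquad\text{for }L=L_i,L_{i+1}.$$

The vertices $p_1,p_2\in L_2$ lie in different cells. If they were adjacent, the two corresponding planes in $\mathcal H_{L_2}$ would meet only in $0$. So they are opposite in $L_2$, and $v$ is a multiple of $\nu(L_2,p_2)$. Likewise $v$ is a multiple of
$$\nu(L_3,p_2)=eu_{p_2}-\nu(L_2,p_2).$$
This is impossible because $e\ne0$.

Thus $\|P_{L_1}P_{L_2}P_{L_3}P_{L_4}\|<1$. The bound is uniform, since there are finitely many configurations modulo $R$. If $L_1,\dots,L_n$ lead towards $y$, property 2 gives $P_{L_1}u_y=P_{L_1}\cdots P_{L_n}u_y$. This proves property 3. ∎

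### 3.3 An inequality for lines

Fix a line $\gamma$ and put
$$v_n=u_{y_n^+}+u_{y_n^-}=eu_{x_n}-u_{x_{n-1}}-u_{x_{n+1}} .$$
The equation at $z_n$ shows that $v_n\in\mathcal H_\gamma\cap\mathcal H_{\gamma_n}$. Let $\Pi_n$ be the projection onto $\mathbb Cv_n$.

**Lemma 8.**

1. $\|h\|_\infty\le C\|Uh\|$ for finitely supported $h$ on a line.
2. There is $\kappa_0<1$ such that $\|P_\gamma P_{\gamma_n}-\Pi_n\|\le\kappa_0$ for all $n$, and $\|P_\gamma P_{\gamma'}\|\le\kappa_0$ for every other line $\gamma'\ne\gamma$.

*Proof.* Let $F=\hat Q_0$ or $F=\hat Q_0\cup\hat Q_1$. We first show that every linear functional on $\mathcal H_F$ has a bounded extension that vanishes on $u_x$ for all $x\in\gamma\setminus F$.

Let $\phi(x)$ be its value on $u_x$, for $x\in F$. Extend $\phi$ to the next cross $\hat Q_n$ in the positive direction as follows. Put $\phi=0$ at $x_{n+1}$, $y_{n+1}^-$, $z_n$ and $\bar z_n^-$. Then solve $T\phi=0$ at $x_n,y_n^\pm,z_n$ for the values at $y_n^+,\bar y_n^\pm,\bar z_n^+$, respectively. Repeat, and proceed symmetrically in the negative direction. After three steps all new values vanish.

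By Lemma 7(1), $Uh\mapsto\sum h\phi$ is well defined on the span of the crosses of the path. It vanishes on all but finitely many $\mathcal K_{Q_n}$, so it is bounded.

The vectors $u_{x_{-1}},u_{x_0},u_{x_1}$ are independent: by (O), a relation among them is $\alpha T\delta_{x_0}$, whose value at $y_0^+$ is $\alpha$. The extension property therefore gives part 1. It also gives
$$\mathcal H_\gamma\cap\mathcal H_F=\mathcal H_{\gamma\cap F}.\tag{2}$$

For part 2, recall that a finite-rank product of two projections has norm less than $1$ if their ranges meet only in $0$. There are three cases.

*The paths of $\gamma$ and $\gamma'$ are disjoint.* They are separated by a side link, say $L=L_0^+$, so $\|P_\gamma P_{\gamma'}\|\le\|P_\gamma P_L\|$. By (2), a vector in $\mathcal H_\gamma\cap\mathcal H_L$ gives a relation $Tf$ supported on $\{x_{-1},x_0,x_1\}\cup L$, with $f$ on $Q_0$. By (O), $f$ is a multiple of $\delta_{x_0}$. Evaluating $Tf$ at $y_0^-$ gives $f=0$.

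In the other two cases, let $F$ be the union of the common crosses. Lemma 7(2) gives $P_\gamma P_{\gamma'}=P_\gamma P_FP_{\gamma'}$. So a vector in $\mathcal H_\gamma\cap\mathcal H_{\gamma'}$ lies in $\mathcal H_F$. By (2) it gives a relation $Tf$ supported on $(\gamma\cup\gamma')\cap F$, with $f$ on the common cells.

*The paths share only $Q_0$.* Then $\gamma'=\gamma_0$. By (O) and evaluation at $y_0^+$, $f$ is a multiple of $\delta_{x_0}-\delta_{z_0}$. The intersection is therefore $\mathbb Cv_0$. Apply the fact recalled above to $P_\gamma-\Pi_0$ and $P_{\gamma_0}-\Pi_0$.

*The paths share $Q_0$ and $Q_1$.* Then $\gamma'$ contains $y_0^+$ and $y_1^-$. Evaluating $Tf$ at $\bar z_0^-,y_{-1}^+,y_0^-,z_0$ shows successively that $f$ vanishes at $z_0,y_0^-,x_0,y_0^+$. Symmetrically, it vanishes on $Q_1$.

Modulo the stabilizer of $\gamma$, we have used only finitely many pairs of subspaces. So $\kappa_0$ is uniform. ∎

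From now on $f$ is finitely supported, $h=Tf$, and $h_\gamma=h\mathbf 1_\gamma$.

**Lemma 9.** For every line $\gamma$, $\ \|f\|_1\le C\sum_{\gamma'\ne\gamma}\|h_{\gamma'}\|_\infty$.

*Proof.* Let $R_L$ be the union of the cells on one side of a link $L$. Green's identity gives
$$\sum_{y\in R_L}h(y)u_y=\sum_{\substack{y\in R_L,\ y'\notin R_L\\ y\sim y'}}\big(f(y')u_y-f(y)u_{y'}\big)\in\mathcal H_L .$$
By Lemma 7(3),
$$\sum_{x\in L}|f(x)|\le C\sum_{y\in R_L}\theta^{\operatorname{dist}(L,y)}|h(y)|.\tag{3}$$
Root $\mathcal T$ at a cell $O$, take $R_L$ to be the side away from $O$, and sum over $L$. This gives $\|f\|_1\le C\|h\|_1$.

Along any line we have
$$f(x_k)=h(y_k^+)+ef(y_k^+)-f(z_k)-f(\bar y_k^+)-f(y_{k+1}^-).$$
Insert this into $h(x_n)=Tf(x_n)$. Then apply (3) to the side links, with $R_L$ away from the path. The result is
$$|h(x)|\le C\sum_{y\in\mathcal C(x)}\theta^{\operatorname{dist}(x,y)}|h(y)|.\tag{4}$$
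Here $\mathcal C(x)$ consists of the vertices off the line of $x$ whose nearest cell on its path is within distance $2$ of $x$.

The *gate* of a line is its cell nearest to $O$. For $M\ge4$, call a vertex *far* if it is at distance more than $M$ from the gate of its line, and *near* otherwise.

Suppose $x$ is far and $y\in\mathcal C(x)$. The geodesic from $O$ to $y$ follows the path of $x$ for at least two links, and this stretch ends within distance $2$ of $x$. So, for a given $y$, there are boundedly many such $x$ at each distance from $y$. If $y$ is also far, the last $M$ links of the geodesic belong to the path of $y$. Distinct paths share at most one link, so in that case $\operatorname{dist}(x,y)\ge M-3$.

Summing (4) over far vertices therefore gives
$$\sum_{\rm far}|h|\le C\sum_{\rm near}|h|+C\theta^M\sum_{\rm far}|h|,$$
with $C$ independent of $M$. Fix $M$ with $C\theta^M\le1/2$. Each line has $2M+1$ near vertices, so $\|h\|_1\le C\sum_{\gamma'}\|h_{\gamma'}\|_\infty$.

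Finally, (4) bounds the term $\|h_\gamma\|_\infty$ by a constant times the sum of the other terms. ∎

Put $N_\gamma=\|Uh_\gamma\|$. Since $\sum_\gamma Uh_\gamma=0$, the triangle inequality gives $N_\gamma\le\sum_{\gamma'\neq\gamma}N_{\gamma'}$. The next lemma bounds the slack from below.

**Lemma 10.** There is $c>0$ such that, for every line $\gamma$ and every finitely supported $f$,
$$\sum_{\gamma'\ne\gamma}N_{\gamma'}-N_\gamma\ \ge\ c\,\|(s_2+s_3)f\|_1 .$$

*Proof.* Write $Uh_\gamma=N_\gamma v$ with $v\in\mathcal H_\gamma$ a unit vector. By Lemma 8(1), the angles between the subspaces $\mathbb Cv_n$ are bounded below. So there is a constant $\delta>0$ such that $\operatorname{dist}(v,\mathbb Cv_n)\ge\delta$ for all but at most one $n$. By Lemma 8(2), there are a constant $\kappa<1$ and an index $n$ such that
$$\|P_{\gamma'}v\|\le\kappa\qquad\text{for all }\gamma'\ne\gamma,\gamma_n .$$

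Put $Z=\sum_{\gamma'\ne\gamma,\gamma_n}N_{\gamma'}$. Pairing $\sum_{\gamma'}Uh_{\gamma'}=0$ with $v$ gives $N_\gamma\le N_{\gamma_n}+\kappa Z$. The left side in the lemma is therefore at least $(1-\kappa)Z$.

The function $f_0=\delta_{x_n}-\delta_{z_n}$ satisfies $(s_2+s_3)f_0=0$. Moreover, $Tf_0$ is supported on $\gamma\cup\gamma_n$, and $U(Tf_0)_{\gamma_n}=v_n$. Choose $\tilde f=f+tf_0$ so that $\xi=U(T\tilde f)_{\gamma_n}$ is orthogonal to $v_n$. By Lemma 8(2) and $UT\tilde f=0$,
$$(1-\kappa_0)\|\xi\|\le\|(1-P_\gamma)\xi\|\le Z .$$
Lemmas 9 and 8(1) now give $\|\tilde f\|_1\le CZ$. Since $\|(s_2+s_3)f\|_1\le2\|\tilde f\|_1$, the lemma follows. ∎

### 3.4 Summing over the lattice

Let $|E|<q$. Choose signs $\epsilon_5,\dots,\epsilon_q$ so that $e=E-\sum_{i\ge5}\epsilon_i$ satisfies $0<|e|<4$. For finitely supported $f$ on $W$, put
$$h=Tf,\qquad g=(A-E)f=h+\sum_{i\ge5}(s_i-\epsilon_i)f .$$
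For a coset $\gamma=xD\subset W$, define $N_\gamma=\|\sum_{t\in D}h(xt)u_t\|$. By invariance of the Gram matrix, this does not depend on the representative $x$. It agrees with the earlier definition on each coset of $R$.

Let $R'=\langle s_4,s_5,\dots,s_q,s_1\rangle$, so that $W=R*_DR'$. Let $\varpi:R'\to D$ be the retraction that kills $s_5,\dots,s_q$. Let $\chi$ be the character of $R'$ that is trivial on $D$ and has $\chi(s_i)=\epsilon_i$ for $i\ge5$.

On a coset $Y=xR'$, define $u'_{xw}=\chi(w)u_{\varpi(w)}$. Then $u'_{ys_i}=\epsilon_iu'_y$ for $i\ge5$, so $\sum_Yhu'=\sum_Ygu'$. Also $\|\sum_\gamma hu'\|=N_\gamma$ for each line $\gamma\subset Y$. Hence, for every such line,
$$\sum_{\gamma'\subset Y,\ \gamma'\ne\gamma}N_{\gamma'}-N_\gamma\ge-\|g\|_{\ell^1(Y)}.\tag{5}$$

The Bass–Serre tree of $R*_DR'$ has the cosets of $R$ and $R'$ as vertices and the lines as edges. Root it at $R'$. At every other vertex apply Lemma 10 or (5), taking $\gamma$ to be the edge towards the root, and add. The left sides telescope to $-\sum_{\gamma\subset R'}N_\gamma\le0$. Thus
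$$c\|(s_2+s_3)f\|_1\le\|g\|_1 .$$

By cyclic symmetry, the same holds for every $s_i+s_{i+1}$. Therefore
$$\sum_i\big\|\,|f|(\cdot\,s_is_{i+1})-|f|\,\big\|_1\le C\|g\|_1 .$$
The elements $s_is_{i+1}$ generate a subgroup of index two in the nonamenable group $W$. By Reiter's characterization of amenability, applied on its two cosets, the left side is at least $c'\|f\|_1$ for some $c'>0$. Finitely supported functions are dense in $\ell^1$, so Proposition 4 follows. ∎

## 4. Proofs of Theorems 1, 2(a) and 2(b)

On $\mathcal X_d$, assumption (P) implies $n>0$ a.e. on $\sigma(A)+(-b,b)$ [BO, Corollary 2.13]. The assertions about positive densities thus follow from Theorem 3 once (1) is checked.

**Theorem 1.** By nonamenability, $\|A\|<q$. Fix $E_*\in(\|A\|,q)$. The best constant in Proposition 4 is 1-Lipschitz in $E$, so it has a positive minimum $c_*$ on $[-E_*,E_*]$. If $\lambda\le\min(c_*/2,\,E_*-\|A\|)$, then (1) holds on this interval, and the interval contains $\sigma(H)$. ∎

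Below, $A_0$ denotes the adjacency operator of $\mathcal G_{4,5}$.

**Theorem 2(b).** Let $|E|<5-2d$, and let $c>0$ be a constant in Proposition 4 valid on $[E-2d,E+2d]$. The Euclidean part of $A$ is the Fourier multiplier $\omega(k)=2\sum_j\cos k_j$.

Let $\tilde\chi$ be a fixed smooth bump, equal to $1$ near its centre, rescaled to width $\delta$ around $k_0$. The Fourier coefficients of $(\omega-\omega(k_0))\tilde\chi$ are $O(\delta^{d+1}(1+\delta|n|)^{-d-1})$. So this multiplier has norm $O(\delta)$ on $\ell^1$.

Hence there are a finite smooth partition of unity $(\chi_j)$ on the torus and points $k_j$ such that $f_j=\chi_jf$ satisfies $\|(\omega-\omega(k_j))f_j\|_1\le\frac c2\|f_j\|_1$. Applying Proposition 4 at energy $E-\omega(k_j)$ gives
$$\tfrac c2\|f_j\|_1\le\|(A-E)f_j\|_1\le C\|(A-E)f\|_1 .$$
Sum over $j$ and argue by compactness as above. Finally, $I\subset\sigma(A)=[-\|A\|,\|A\|]$ by [BO, Lemma 3.6]. ∎

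**Theorem 2(a).** It suffices to prove $\|A_0f\|_1\ge\frac35\|f\|_1$. By duality, it is enough to solve $A_0\phi=g$ with $\|\phi\|_\infty\le5/3$ whenever $\|g\|_\infty\le1$.

A *parent* of a vertex is a neighbour closer to $o$, and its other neighbours are its *children*. Each vertex other than $o$ has one or two parents; call this number its *type*. Let $\operatorname{Des}(x)$ be the set of generators leading from $x$ to a parent. Its elements commute. For $s_i\notin\operatorname{Des}(x)$, the normal form in $W$ gives [BO, proof of Lemma 3.4]
$$\operatorname{Des}(xs_i)=\{s_i\}\cup\big(\operatorname{Des}(x)\cap\{s_{i-1},s_{i+1}\}\big).$$
Thus a vertex of type $j$ has $3-j$ children of type 1 and two of type 2. The parents of a type 2 vertex are $ps_i$ and $ps_{i+1}$, with a common parent $p$. They are not both of type 2, because $s_{i-1}$ and $s_{i+2}$ do not commute.

Set $\phi(o)=0$ and $\phi(s_i)=g(o)/5$. Proceed sphere by sphere. The values at the children of $x$ must sum to $a(x)=g(x)-\sum_{\text{parents}}\phi$.

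* Give each child of a type 2 vertex $x$ the value $a(x)/3$. Its modulus is at most $13/9$.
* Give the value $0$ to each vertex with two parents of type 1.
* If $x$ has type 1, give its two type 1 children the common value that satisfies the equation at $x$.

In the last case, let $p$ be the parent of $x$. Suppose $x$ shares a child with $k\le2$ vertices $x'$ of type 2. Each has parents $p$ and some $p'$. The assigned value is
$$\frac12\Big(g(x)-\frac13\sum g(x')-\Big(1-\frac k3\Big)\phi(p)+\frac13\sum\phi(p')\Big),$$
whose modulus is at most $\frac12(\frac53+\frac53)$. This closes the induction.

It remains to show that $\sigma(A_0)$ contains an interval around $0$. Place $o$ at the centre of the Poincaré disc. Let $\mathcal E_k$ and $\mathcal O_k$ be the $\ell^2$ functions on even and on odd vertices that are multiplied by $e^{2\pi ik/5}$ under rotation by $2\pi/5$. Let $J$ be multiplication by $x/|x|$, with value $0$ at $o$.

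The map $J:\mathcal E_0\to\mathcal E_1$ has index $1$, while $J:\mathcal O_0\to\mathcal O_1$ has index $0$. The commutator $[A_0,J]$ is compact, since Euclidean edge lengths tend to zero. If $A_0$ were invertible, the maps $A_0J,\,JA_0:\mathcal E_0\to\mathcal O_1$ would have different indices, which is impossible. So $0\in\sigma(A_0)$.

The spectrum is symmetric and has finitely many components [BO, Lemma 3.7]. It has no isolated points, since $A_0$ has no eigenvalues [N]. Hence it contains an interval around $0$. ∎

## 5. Proof of Theorem 2(c)

This section follows the spectral-edge strategy of [AW2], using fractional moments [AM].

**Input from [BO].** Let $p_m$ be the law of simple random walk on $\mathcal X_d$ after $m$ steps, and let $h_{\rm rw}=\lim_m-\frac1m\sum p_m\log p_m$. Lemma 4.4 of [BO] uses only that $\rho$ is compactly supported and dominated by a multiple of a Cauchy density. That lemma and [BO, Proposition 4.2] give the following, with a constant $C_{\rm gl}$ depending only on $\rho$.

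* **(B1)** For each $m$, $\mathbb E\log^2|G_{xo}(E+i\eta)|$ is bounded uniformly over $|E|\le E_+$, $0<\eta\le1$ and $1\le\operatorname{dist}(o,x)\le m$.
* **(B2)** Let $n>0$ a.e. on a nondegenerate compact interval $I$, and let $m$ be odd. Suppose numbers $b_x\ge0$ satisfy $\sum p_m(x)b_x<mh_{\rm rw}$ and $\mathbb E\log^-|G_{xo}(E+i0)|+C_{\rm gl}\le b_x$ for $x\in\operatorname{supp}p_m$ and a.e. $E\in I$. Then $H$ is purely a.c. with positive densities on $I$.

**The free norm.** Put $r=\|A_0\|$. On an edge from a parent $x$ to a child $y$, use $2|f(x)f(y)|\le\alpha|f(x)|^2+\alpha^{-1}|f(y)|^2$, with $\alpha=1/2$ or $4/5$ according as $y$ has type 1 or 2. Summing gives $r\le23/5$. Hence
$$\beta:=E_++\lambda=r+2d+2\lambda<\Delta:=5+2d .$$

**Removing rare cubes.** Tile each copy $\mathbb Z^d\times\{g\}$ by cubes of side $N$. Call a cube *bad* if the lowest eigenvalue of its nonnegative Neumann Laplacian plus $\lambda-V$ is less than $4\delta:=c_0N^{-2}$. For small $c_0>0$ and large $N$, the Lifshitz estimate [Ki, §6.2] gives $\mathbb P(\text{bad})\le e^{-c_0N^d}$.

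Let $\mathcal B$ be the union of the bad cubes. Put $H'=H-\mathbf 1_{\mathcal B}$, with resolvent $G'$. Then $H'=A_0+\bigoplus_gh_g$, where $h_g\le2d+\lambda-4\delta$ by Neumann bracketing.

Let $|z-E_+|\le\delta$. Then $\|(z-h_g)^{-1}\|\le(r+3\delta)^{-1}$. After conjugation by $e^{c\delta|n-n'|}$ with $c$ small, the norm is still at most $(r+2\delta)^{-1}$. Expanding in $A_0$ gives, for $x=(n,g)$ and $y=(n',g')$,
$$|G'_{xy}|\le k(x,y):=e^{-c\delta|n-n'|}\,\mathsf R_{2\delta}(g,g'),\qquad \mathsf R_t=(r+t-A_0)^{-1}.$$
With $j=\operatorname{dist}(g,g')$, the Neumann series gives
$$6^{-j-1}\le \mathsf R_{2\delta}(g,g')\le\Big(\frac{r+\delta}{r+2\delta}\Big)^{j+1}\mathsf R_\delta(g,g').$$
Take $s=1-c_1\delta$ with $c_1>0$ small. Then $\mathsf R_{2\delta}(g,g')^s\le\mathsf R_\delta(g,g')$. By interpolation, $A_0$ has norm at most $r^s5^{1-s}\le r+\delta/2$ on $\ell^{2/s}$. So the operator $K$ with kernel $k^s$ has norm at most $N^C$ on $\ell^{2/s}$.

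**Comparing resolvents.** Let $\operatorname{Im}z>0$ and $\varphi(x)=\mathbb E|G_{xo}|^s$. By Jensen's inequality, $\varphi\in\ell^{2/s}$. Resample the potential in the cube $\Lambda\ni y$, and call the new resolvent $\tilde G$. The resolvent identity gives
$$|G_{yo}|^s\le\sum_{y'\in\Lambda}\big(1+|2\lambda G_{yy'}|^s\big)|\tilde G_{y'o}|^s .$$
Given the potential outside $\Lambda$, the resolvent $\tilde G$ is independent of $V|_\Lambda$. The conditional a priori bound [AM, AW3] is $\mathbb E_\Lambda|G_{yy'}|^t\le C/(1-t)$ for $\frac12\le t<1$. Hölder's inequality with $t=(1+s)/2$ yields
$$\mathbb E\big[\mathbf 1_{y\in\mathcal B}|G_{yo}|^s\big]\le CN^2e^{-cN^{d-2}}\sum_{y'\in\Lambda}\varphi(y').$$

Since $G=G'-G'\mathbf 1_{\mathcal B}G$ and $d\ge3$, it follows that $\mathbb E|G_{xo}-G'_{xo}|^s\le(K'\varphi)(x)$, where $K'$ has norm at most $N^Ce^{-cN}$ on $\ell^{2/s}$. From $\varphi\le K\delta_o+K'\varphi$ we get $\|\varphi\|_{2/s}\le N^C$ for large $N$. Therefore
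$$\mathbb E|G_{xo}-G'_{xo}|^s\le N^Ce^{-cN}.\tag{6}$$

**Conclusion.** Fix an odd $m$, and put $I=[E_+-\delta^3,E_+]$. Let $z=E+i\eta$ with $E\in I$ and $0<\eta\le\delta^3$. Then $\|G'(z)-G'(E_+)\|\le\delta$.

The walk expansion of $(E_+-H')^{-1}$ has nonnegative terms. If no bad cube meets the ball of radius $m$ about $o$, it gives
$$|G'_{xo}(E_+)|\ge a_x:=\Delta^mp_m(x)\beta^{-m-1}.$$
Here $a_x\le1$, because $\|A\|\le\beta$. By (6), for each $x\in\operatorname{supp}p_m$ the probability that $|G_{xo}(z)|<a_x/2$ tends to zero as $N\to\infty$, uniformly in $z$.

By (B1) and Fatou's lemma, for large $N$ the bound on $\mathbb E\log^-|G_{xo}|$ in (B2) holds with $b_x=-\log(a_x/2)+1+C_{\rm gl}$. These numbers satisfy
$$\frac1m\sum_xp_m(x)b_x\ \longrightarrow\ h_{\rm rw}-\log(\Delta/\beta)<h_{\rm rw}\qquad(m\to\infty).$$
Choose $m$ large and then $N$ large. Since $n>0$ a.e. on $I$ by [BO, Corollary 2.13], (B2) completes the proof. ∎
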